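\documentclass[aps,prl,twocolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\mis}{\operatorname{mis}}

\begin{document}
\title{Exact dynamical l-bits in curved Stark potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Strongly tilted spin chains have been argued to host dynamical l-bits, quasi-local operators that oscillate for times exponentially long in the tilt $W$. We prove that curvature of the potential allows an \emph{exact} l-bit algebra. For the XXZ chain in the potential $Wr+\alpha r^2$, with any $\alpha>0$ and large $W$, a typical, arbitrarily weak perturbation of the fields yields a complete set of conserved quasi-local l-bits. Each precesses at a frequency fixed by the others. This holds for all times, energies, fillings and system sizes, with no assumption on level statistics, and it implies undamped many-body Bloch oscillations. The result extends to gradients growing as $r^a$ with $a>1/2$, and this exponent is sharp. For sufficiently steep potentials the perturbation can be analytic at infinity, so that no lattice-scale disorder is needed. For the exactly linear tilt we show that the previously proposed l-bits have a lifetime of order $W^2$, not an exponential one.
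\end{abstract}
\maketitle

{\it Introduction ---}
A particle on a lattice can be localized by disorder \cite{Anderson} or by a uniform force \cite{Wannier}. The survival of localization at a positive density of interacting particles is called many-body localization (MBL). Its strongest form is a complete set of quasi-local conserved spins, the l-bits \cite{lbits}.

L-bits have been hard to construct rigorously. Imbrie's argument for strongly disordered chains \cite{Imbrie} and its recent developments \cite{DHH,Borgnia} assume an unproven bound on level attraction. Without that assumption, full MBL is known for an Ising chain with heavy-tailed weak bonds \cite{Borgnia}, and for general strongly disordered chains on an event whose guaranteed probability is exponentially small in the length \cite{DGHP}. The random XXZ chain is also understood in fixed energy intervals \cite{EK}.

Stark MBL (SMBL) replaces strong disorder by a tilt. It was found numerically in chains with an added weak curvature \cite{Schulz} or weak disorder \cite{Nieuwenburg}, and its signatures have been observed \cite{Morong}. Gunawardana and Bu\v{c}a \cite{GB} explained its oscillations by \emph{dynamical} l-bits. Using prethermalization theory \cite{ADHH}, they argued that these last for a time exponential in the tilt, with or without a quadratic term. Since then, a symmetry has been shown to obstruct localization at infinite time for the pure tilt \cite{Kloss}, and Stark localization has been proven at fixed particle number \cite{DHLV,SKK}. The latter results do not reach positive density.

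In this Letter we prove SMBL for the entire spectrum of the nearest-neighbour XXZ chain in a curved potential, uniformly in its length. The l-bits are conserved exactly, so no time cutoff appears. To our knowledge this is the first such result for a Stark chain. We also show that a change of the linear potential is necessary, because the exponential lifetime stated in Ref.~\cite{GB} does not hold for it.

{\it Model ---}
We consider
\begin{multline}
H=J\sum_{r=1}^{L-1}(S^x_rS^x_{r+1}+S^y_rS^y_{r+1})\\
+\Delta\sum_{r=1}^{L-1}S^z_rS^z_{r+1}+\sum_{r=1}^{L}\epsilon_rS^z_r
\end{multline}
and call the three sums $H_{\rm XX}$, $H_{\rm ZZ}$ and $M$. The field is $\epsilon_r=\bar\epsilon_r+\xi_r$, where $\bar\epsilon$ is any sequence with
\begin{equation}\label{grad}
\bar\epsilon_{r+1}-\bar\epsilon_r\ge\Gamma_r:=W+\alpha r^a .
\end{equation}
The main example is $\bar\epsilon_r=Wr+\alpha r^2$, which has $a=1$. The curvature $\alpha>0$ does not depend on $L$.

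As in Kolmogorov-Arnold-Moser (KAM) theory, a small set of resonant potentials must be excluded. Let $\theta_1,\theta_2,\dots$ be independent and uniform in $[-\delta,\delta]$, and let $X=\lfloor W^{1/a}\rfloor$. We treat two families:
\begin{align*}
{\rm(I)}\quad&\xi_r=\theta_r\Gamma_r^{-\nu},\qquad a>\tfrac12,\quad 0\le\nu<2-\tfrac1a,\\
{\rm(II)}\quad&\xi_r=\sum_{n\ge2}\theta_n(X+r)^{-n},\qquad a\ge a_0 .
\end{align*}
In (I) the perturbation can be far weaker than $J$ and $\Delta$, and for $\nu>0$ it vanishes at infinity. In (II) it is a convergent power series in $1/(X+r)$, with no roughness on the lattice scale. Our unoptimized proof gives $a_0=10^{17}$, so (II) is a statement of principle.

{\it Dynamical l-bits ---}
A dynamical l-bit is a quasi-local operator $A$ with $[H,A]=\omega A$ \cite{GB}. Then $A(t)=e^{iHt}Ae^{-iHt}$ changes only by a phase. At $J=0$ there are four at each bulk site,
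\begin{align}
A_1&=S^+_r(1-4S^z_{r-1}S^z_{r+1}),\nonumber\\
A_2&=S^+_r(S^z_{r-1}-S^z_{r+1}),\label{four}\\
A_{3,4}&=S^+_r(1\pm2S^z_{r-1})(1\pm2S^z_{r+1}).\nonumber
\end{align}
They express the fact that the precession frequency of $S^+_r$ is set by the two neighbouring spins. For $J\ne0$ we allow the frequency to depend on more distant l-bits as well, and we bound this dependence.

{\it Exact dynamical l-bits in SMBL ---}
Our main result is the following.

\begin{theorem}\label{main}
Fix $J,\Delta\in\mathbb R$, $\alpha,\delta>0$, and exponents as in {\rm(I)} or {\rm(II)}. There are $c,W_0>0$ such that, for $W\ge W_0$ and any $\bar\epsilon$ obeying \eqref{grad}, the following holds on a set of $\theta$ of probability at least $1-W^{-c}$, simultaneously for all $L$.

There is a unitary $Y$ with $Y^\dagger HY$ diagonal in the $S^z$ basis. Put $\tau^\mu_r=YS^\mu_rY^\dagger$ for $\mu=x,y,z,\pm$, and
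\begin{equation}
\varepsilon_r(d)=(W+r+d)^{-c(d+1)} .
\end{equation}

{\rm(a)} $\|\tau^\mu_r-S^\mu_r\|\le\varepsilon_r(0)$. For each $d\ge1$, $\tau^\mu_r$ is within $\varepsilon_r(d)$ in norm of an operator supported in $[r-d,r+d]$.

{\rm(b)} The relations
\begin{equation}\label{algebra}
[H,\tau^z_r]=0,\qquad[H,\tau^+_r]=\Omega_r\tau^+_r
\end{equation}
are exact, where $\Omega_r$ is a real function of the $\tau^z_{r'}$, $r'\ne r$. For each $d\ge1$, those with $|r'-r|\le d$ determine $\Omega_r$ to within $\varepsilon_r(d)$.
\end{theorem}

To obtain scalar frequencies, choose signs $\sigma_{r'}=\pm1$ and set
\begin{equation}
A_\sigma(r)=\tau^+_r\prod_{0<|r'-r|\le d}\left(\tfrac12+\sigma_{r'}\tau^z_{r'}\right).
\end{equation}
These operators sum to $\tau^+_r$, and by (b)
\begin{equation}
\|A_\sigma(r)(t)-e^{i\omega_\sigma t}A_\sigma(r)\|\le|t|\,\varepsilon_r(d)
\end{equation}
for suitable real $\omega_\sigma$. For $d=1$ they span the dressed versions of \eqref{four}. For $d\ge W$ their lifetime exceeds $W^{cW}$, uniformly in $L$, and for $d\ge L$ it is infinite.

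The proof is in the Supplementary Material. Its idea is as follows. A process spanning $\ell$ sites near $x=X+r$ has amplitude $x^{-O(\ell)}$, while its energy denominator can be as small as $e^{-O(\ell)}$. Since the chain has an end, about $\ln x$ KAM steps matter at $x$. If each denominator is given its worst value, each step lowers the spatial decay rate by a constant. This is affordable only for large $a$.

Imbrie observed that denominators should instead be estimated jointly \cite{Imbrie}, which Ref.~\cite{DGHP} does with a diagrammatic expansion. We use a short counting argument. The denominators from $p$ consecutive scales are controlled by two linearly independent families, so their total cost is bounded independently of $p$. Taking $p$ large reaches every $a>1/2$. In (II) the difficulty is that a smooth perturbation barely detunes a process that conserves many multipole moments. We detune it with a polynomial of degree $O(\sqrt\ell)$, adapting an idea of Borwein, Erd\'elyi and K\'os \cite{BEK}.

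{\it Necessity of the curvature ---}
A linear tilt leaves the pair hopping $\downarrow\uparrow\uparrow\downarrow\,\leftrightarrow\,\uparrow\downarrow\downarrow\uparrow$ resonant, with amplitude of order $J^2\Delta/W^2$ \cite{pair}. This known process limits Theorem~\ref{main}. Write $\langle\cdot\rangle=2^{-L}\operatorname{Tr}(\cdot)$.

\begin{theorem}\label{nogo}
Let $J\Delta\ne0$. In each case below there are $t_0,c_0,C>0$ such that the statement holds for all large $W$.

{\rm(a)} If $\epsilon_r=Wr$ and $2\le r\le L-4$, then
\begin{equation}\label{decay}
\langle S^z_r(t)S^z_r\rangle\le\tfrac14-c_0
\end{equation}
at $t=t_0W^2$. Moreover, for all $t$ and with the $J=0$ frequencies $\omega_j$,
\[
\|A_j(t)-e^{i\omega_jt}A_j\|\le C(W^{-1}+|t|W^{-2}).
\]

{\rm(b)} Let $\xi_r=\theta_r$, and let equality hold in \eqref{grad} with $0<a\le1/2$. Almost surely there are infinitely many $r$ for which \eqref{decay} holds at $t=t_0\Gamma_r^2$, for every $L\ge r+4$.
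\end{theorem}

Note that $\frac12+S^z_r=\frac14A_1A_1^\dagger+\frac1{16}(A_3A_3^\dagger+A_4A_4^\dagger)$. By (a), operators within $o(1)$ of the $A_j$ cannot all evolve by a phase, up to $o(1)$, until time $t_0W^2$. The set \eqref{four} therefore has a lifetime of order $W^2$. The argument of Ref.~\cite{GB} identifies the effective Hamiltonian of Ref.~\cite{ADHH} with its leading term $H_{\rm ZZ}+M$, but the difference is only polynomially small in $W$. Part (b) shows that the conclusion of Theorem~\ref{main} fails for $a\le1/2$. It does not exclude weaker forms of localization there.

{\it Bloch oscillations and nonthermal eigenstates ---}
Theorem~\ref{main} gives $\|S^z_r(t)-S^z_r\|\le2\varepsilon_r(0)$ for all $t$. Every initial state thus keeps its magnetization profile forever. Every eigenstate $Y|\sigma\rangle$ is polarized to within $\varepsilon_r(0)$ at each site, so the nonthermal states created by the $\tau^+_r$ span the whole Hilbert space.

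Now apply the pulse $e^{-i\pi S^y_r/2}$ to any of these eigenstates, and call the result $\psi$. Replacing $S_r$ by $\tau_r$ in the pulse and in the observable, and using \eqref{algebra}, gives
\begin{equation}
\langle\psi|S^+_r(t)|\psi\rangle=\pm\tfrac12e^{i\Omega_r(\sigma)t}+O(\varepsilon_r(0))
\end{equation}
uniformly in $t$ and $L$. These oscillations are undamped at every filling.

At infinite temperature different values of $\Omega_r$ can dephase, but only slowly. Let $F(t)=\langle S^+_r(t)S^-_r\rangle=\int e^{i\omega t}d\mu(\omega)$, and choose $d\ge1$ with $\varepsilon_r(d)\le1/T$. The frequencies in $\tau^+_r$ lie in at most $4^d$ disjoint sets of diameter at most $2/T$. By (a) these sets carry $\mu$-mass at least $1/4$. Fej\'er's kernel and the Cauchy-Schwarz inequality give
\begin{equation}
\frac1T\int_0^T|F|^2dt\ge\frac12\iint\operatorname{sinc}^2\frac{T(\omega-\omega')}2\,d\mu\,d\mu\ge\frac{4^{-d}}{50}.
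\end{equation}
One can take $d=O(\ln T/\ln\ln T)$. Hence the mean-square amplitude decays more slowly than any power of $T$, uniformly in $L$.

{\it Conclusion ---}
A growing gradient and a typical weak perturbation give the tilted XXZ chain an exact and complete l-bit algebra. For weak independent fields the threshold $a=1/2$ is the point where $\sum_r\Gamma_r^{-2}$, which counts pair-hopping resonances, begins to converge. The proof uses an unbounded gradient and infinitely many parameters. It leaves open the exactly quadratic potential with $\xi=0$, and the true threshold for the family (II).

\clearpage
\onecolumngrid
\begin{center}
\textbf{\large Supplementary Material: Exact dynamical l-bits in curved Stark potentials}
\end{center}
\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}

Sections A to G prove Theorem~\ref{main}, and Section H proves Theorem~\ref{nogo}. The algebraic form of the iteration, with matrix units and telescoped denominators, follows Refs.~\cite{Imbrie,DGHP,DHH}. KAM schemes with spatial weights go back to Ref.~\cite{KAM}. No estimate from these works is assumed.

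\section{A--- Notation and a commutator bound}

Label sites by $x=X+r$, so that $\Gamma\asymp x^a$, and work on the half-line $x>X$. A \emph{unit} $g=|\sigma\rangle\langle\sigma'|$ consists of a finite interval $I_g$ and two $S^z$ configurations on it. It acts as the identity elsewhere. Write $|g|$ for the number of its sites and $x_g=\min I_g$. The product of two overlapping units is zero or a unit on the union, which agrees with the factors outside the overlap. The \emph{core} of an off-diagonal unit is its restriction to the smallest interval containing all flipped sites. The letter $\kappa$ always denotes a core.

An \emph{interaction} is a formal sum $V=\sum_gV_g\,g$. Commutators are expanded unit by unit, omitting disjoint pairs. For a positive weight $w$ let
\[
\|V\|_w=\sup_y\sum_{g:\,y\in I_g}|V_g|\,w(g).
\]
In every construction below, the coefficient of $g$ is built only from units inside $I_g$. It therefore depends only on the fields in $I_g$. Discarding the units not contained in $[X+1,X+L]$ gives the construction for length $L$, and operator identities are meant in these finite chains.

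\begin{lemma}\label{lie}
Let $t>0$ and $n\ge1$. Suppose that $w(g)\le w'(h_0)\prod_{i=1}^nw''(h_i)\,e^{-t\sum_{i=0}^n|h_i|}$ whenever $g$ arises from $h_0$ by successive left or right multiplications with overlapping units $h_1,\dots,h_n$. Then
\[
\tfrac1{n!}\|\ad_B^nV\|_w\le(4\|B\|_{w''}/t)^n\|V\|_{w'} .
\]
\end{lemma}
\begin{proof}
This is a standard estimate (cf.\ \cite{ADHH}). Let $\|\cdot\|_{(t)}$ have weight $e^{t|g|}$. A site of a product lies in one factor $h$, and the other factor contains one of the $|h|$ sites of $h$. Since $|h|\le e^{t''|h|}/(et'')$,
\[
\|[B,V]\|_{(t')}\le\frac4{et''}\|B\|_{(t'+t'')}\|V\|_{(t'+t'')},
\]
even when all products are added with positive signs. Apply this $n$ times, with $t''=t/n$, to the coefficients $|B_h|w''(h)e^{-t|h|}$ and $|V_h|w'(h)e^{-t|h|}$. Then use $n!\ge(n/e)^n$.
\end{proof}

The scales are $\ell_j=(3/2)^j\ell_0$ with $\ell_0=10^{12}$. We choose parameters such that
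\begin{equation}\label{par}
a>\frac\beta2+b(\ell_0+12),\qquad144\eta+\frac{2600}{\eta p}\le\frac b6 .
\end{equation}
In case (I), take $\beta=1+a\nu<2a$, then $b>0$ small, $\eta\in(0,1]$ small, an integer $p$ large, and $q=\lceil4p(3/2)^p/\eta\rceil$. In case (II), take $\beta=\eta=p=q=1$ and $b=2\cdot10^4$. In both cases put $\lambda=13+4\ln(3q)$. \emph{Stage} $s$ consists of the steps $ps\le j<p(s+1)$, and $N_s=\ell_{ps}$.

Constants $C,c$ depend only on these parameters and on $J,\Delta,\alpha,\delta,a,\nu$. We take $X$ large last. For fixed $C,c$ we then have $(C\ell)^{C\sqrt\ell}\le X^{c\ell^{3/4}}$ for all $\ell\ge\ell_0$. We also use, for $y\in I_g$,
\begin{equation}\label{elem}
x_g\ge y/|g|,\qquad\prod_{y'\in I_g}y'\ge\big(\max(y,|g|)/e\big)^{|g|}.
\end{equation}
The second bound follows from $z!/(z-n)!\ge(z!)^{n/z}\ge(z/e)^n$ with $z=\max I_g$.

\section{B--- Removing the fast hopping}

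Let $F_x=\epsilon_{x+1}-\epsilon_x$ and $T_x=S^+_{x+1}S^-_x$, so that $[M,T_x]=F_xT_x$. We allow complex perturbations with $|\xi_x|\le\delta+1$, for which $\operatorname{Re}F_x\ge\Gamma_x/2$. The generator $B'=\sum_x\frac J{2F_x}(T_x-T_x^\dagger)$ satisfies $[B',M]=-H_{\rm XX}$. Hence $e^{B'}He^{-B'}=M+H_{\rm ZZ}+Q+Q'$, where
\[
Q=[B',H_{\rm ZZ}+\tfrac12H_{\rm XX}],\qquad Q'=\sum_{n\ge2}\frac1{n!}\ad_{B'}^n\Big(H_{\rm ZZ}+\frac n{n+1}H_{\rm XX}\Big).
\]
The diagonal part of $Q$ is $Q_{\rm d}=\sum_x\frac{J^2}{4F_x}(S^z_{x+1}-S^z_x)$, written in two-site units. Because $T_xT_{x\pm1}^\dagger=T_{x\pm1}^\dagger T_x=0$, each unit of $Q_{\rm o}=Q-Q_{\rm d}$ moves one up spin by one or two sites. Its frequency under $M$ is $\pm F_x$ or $\pm(F_x+F_{x+1})$. Dividing each coefficient by this frequency defines $B''$, with $[B'',M]=-Q_{\rm o}$. Then $e^{B''}e^{B'}He^{-B'}e^{-B''}=E_0+V_0$, where
\begin{equation}\label{V0}
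E_0=M+H_{\rm ZZ}+Q_{\rm d},\qquad V_0=Q'+\sum_{n\ge1}\frac1{n!}\ad_{B''}^n\Big(H_{\rm ZZ}+Q+Q'-\frac{Q_{\rm o}}{n+1}\Big).
\end{equation}

Give the units of $B'$ degree one and those of $B''$ degree two. Such a unit, of degree $k$ and with left end $x$, has at most three sites and a coefficient at most $C\Gamma_x^{-k}$. Each term of $V_0$ is a product of one bond unit, $n'$ units of $B'$ and $n''$ units of $B''$. Its degree is $n'+2n''\ge2$ and its prefactor is at most $C/(n'!\,n''!)$. With $n=n'+n''$, at most $C^nn!$ of these products contain a given site. Their prefactors therefore sum to at most $C^n$.

If the generator units in a product $g$ have left ends $x_i$ and degrees $k_i$, then
\[
w_*(g):=x_g^{\beta+2b\ell_0}\prod_{y\in I_g}y^{3b}\le\prod_i(2x_i)^{k_i(\beta/2+b\ell_0+12b)} .
\]
By \eqref{par}, each generator contributes a net factor at most $CX^{-c}$. Thus
\begin{equation}\label{start}
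\|V_0\|_{w_*}\le1,
\end{equation}
even when each coefficient is replaced by its supremum over the allowed complex fields.

\section{C--- The iteration}

Suppose that the Hamiltonian has the form $E_j+V_j$, where $E_j$ consists of diagonal units of length at most $\ell_j$. Split $V_j=D_j+O_j+R_j$. Here $D_j$ and $O_j$ contain the diagonal and the off-diagonal units of length at most $\ell_{j+1}$, and $R_j$ contains the longer units. For $g=|\sigma\rangle\langle\sigma'|$, let $\omega_j(g)$ be the energy of $\sigma$ minus that of $\sigma'$, computed from the units of $E_j$ inside $I_g$. Only units that meet the core of $g$ contribute.

Let $h$ be off-diagonal, and let $g$ extend $h$ by $m$ unflipped sites on the left and $n$ on the right. Let $\omega_{m',n'}$ be $\omega_j$ of the restriction of $g$ that keeps $m'$ and $n'$ of these sites. Define
\[
c(h,g)=\omega_{m,n}^{-1}-\omega_{m-1,n}^{-1}-\omega_{m,n-1}^{-1}+\omega_{m-1,n-1}^{-1},\qquad B_j=\sum_hO_{j,h}\sum_gc(h,g)\,g,
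\]
omitting terms with an index $-1$. The coefficient $c(h,g)$ vanishes if $m$ or $n$ exceeds $\ell_j$. In a matrix element the sum over $m,n$ telescopes to the inverse of the full energy difference. Hence $[B_j,E_j]=-O_j$, and $e^{B_j}(E_j+V_j)e^{-B_j}=E_{j+1}+V_{j+1}$ with
\begin{equation}\label{step}
E_{j+1}=E_j+D_j,\qquad V_{j+1}=R_j+\sum_{n\ge1}\frac1{n!}\ad_{B_j}^n\Big(V_j-\frac{O_j}{n+1}\Big).
\end{equation}
For real fields $V_j$ is Hermitian and $B_j$ is anti-Hermitian, because $\omega_j(g^\dagger)=-\omega_j(g)$.

\section{D--- The non-resonance condition and the weights}

We define decreasing parameter sets $G_s$, with $G_{-1}$ the whole space. Let $\theta\in G_{s-1}$. The induction in Section E shows that $E_{ps}$ is then defined. Put
\[
\vartheta_s(x)=x^{-\beta-b\sqrt{N_s}},\qquad u(\kappa)=\max\Big\{0,\ \sup_{g\text{ with core }\kappa}\ln\frac{\vartheta_s(x_\kappa)}{|\omega_{ps}(g)|}\Big\}.
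\]
For $I_\kappa\subset I_g$, let $\mis(\kappa,g)$ count the sites of $I_\kappa$ at which $\kappa$ and $g$ have different pairs $(\sigma_y,\sigma'_y)$. Call a list of cores \emph{triangular} if its left ends are all distinct or its right ends are all distinct. We put $\theta$ in $G_s$ if
\begin{equation}\label{NR}
\sum_i\big[u(\kappa_i)-\lambda\mis(\kappa_i,g)\big]\le12|g|
\end{equation}
for every unit $g$ with $|g|\le2N_{s+1}$ and every triangular list of at most $q$ cores inside $I_g$. In particular,
\begin{equation}\label{single}
u(\kappa)\le12|\kappa|\qquad\text{for }|\kappa|\le2N_{s+1}.
\end{equation}

Fix $\theta\in G_s$ and a step $j$ of stage $s$. The cost of the denominators of scale $j$ that can be hidden in a unit $g$ is
\begin{equation}
\Phi_j(g)=\max_{\mathcal F}\sum_{\kappa\in\mathcal F}\big[u(\kappa)-\lambda\mis_{\mathcal F}(\kappa,g)\big]\ge0 .
\end{equation}
Here $\mathcal F$ is any finite list, possibly empty, of cores inside $I_g$ with $\eta\ell_j\le|\kappa|\le\ell_{j+1}$. The quantity $\mis_{\mathcal F}(\kappa,g)$ counts the sites of $I_\kappa$ that are mismatched with $g$ or belong to another member of $\mathcal F$.

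Since $\lambda>12$, deleting a member that is covered by the others increases the sum. So the maximum exists, and an optimal list covers each site at most twice. Joining optimal lists for overlapping $g$ and $h$ creates new penalties only in the overlap, at most four per site. Therefore, if $gh\ne0$,
\begin{equation}\label{super}
\Phi_j(gh)\ge\Phi_j(g)+\Phi_j(h)-4\lambda|I_g\cap I_h| .
\end{equation}

The key estimate is the next one, whose right side does not depend on $p$.

\begin{lemma}\label{count}
For $\theta\in G_s$ and every unit $g$, $\ \sum_{j\text{ in stage }s}\Phi_j(g)\le432|g|/\eta$.
\end{lemma}
\begin{proof}
In case (II) there is one term, which is at most $24|g|$ by \eqref{single}. In case (I), choose optimal lists $\mathcal F_j$ and put $v(\kappa)=u(\kappa)-\lambda\mis(\kappa,g)$. It suffices to bound the sum of the positive $v(\kappa)$.

Cut $I_g$ into blocks of $\lfloor N_{s+1}\rfloor$ sites, the last possibly shorter. A window is the union of two consecutive blocks, or $I_g$ if there is only one block. Each member lies in a window, and the windows have total length at most $2|g|$. Fix a window $K$, and let $\mathcal F$ list the members of all the $\mathcal F_j$ that lie in $K$ and have $v>0$. There are at most $\sum_j4N_{s+1}/(\eta\ell_j)\le q$ of them.

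We claim that a sublist of $\mathcal F$ with $n_L$ different left ends and $n_R$ different right ends has at most $9(n_L+n_R)/\eta$ members. View its members as real intervals $[x_\kappa,x_\kappa+|\kappa|]$. Their endpoints cut out fewer than $n_L+n_R$ bounded gaps. Let each member spread mass one uniformly over its interval. A gap of length $l$ lies in at most two members of each $\mathcal F_j$, and in none unless $\ell_{j+1}\ge l$. It receives mass at most
\[
\sum_{j:\,\ell_j\ge2l/3}\frac{2l}{\eta\ell_j}\le\frac9\eta,
\]
which proves the claim.

For each left end occurring in $\mathcal F$, select a member with the largest $v$. This gives a triangular list $\mathcal L$, and the right ends give a triangular list $\mathcal R$. Apply the claim to the sublist $\{v>t\}$ and integrate over $t>0$. Then apply \eqref{NR} to the restriction of $g$ to $K$:
\[
\sum_{\mathcal F}v\le\frac9\eta\Big(\sum_{\mathcal L}v+\sum_{\mathcal R}v\Big)\le\frac{216}\eta|K| .
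\]
Summing over the windows completes the proof.
\end{proof}

For $j$ in stage $s$ define
\begin{align*}
m_j(y)&=b\ln y-144\eta\,\#\{i<j:\ell_i\le4y\}-\frac{2600}\eta\,\#\{s'<s:\eta N_{s'}\le2y\},\\
\Psi_j(g)&=\sum_{y\in I_g}m_j(y)-3\sum_{i=ps}^{j-1}\Phi_i(g).
\end{align*}
By \eqref{par}, $m_j(y)\ge b\ln y-\frac{b\ln y}{6\ln(3/2)}-C\ge\frac b2\ln y$. For large $X$ the functions $\Psi_j$ have three properties.

(W1) $\Psi_j(g)\ge\frac b4\sum_{y\in I_g}\ln y$. This follows from Lemma~\ref{count}.

(W2) $\Psi_j(gh)\le\Psi_j(g)+\Psi_j(h)$ for overlapping units with $gh\ne0$. This follows from \eqref{super} and $m_j\ge12p\lambda$. Also, adding a site $y$ to a unit raises $\Psi_j$ by at most $b\ln y$, because no $\Phi_i$ decreases.

(W3) $\Psi_{j+1}\le\Psi_j$. If $|g|\ge\ell_j/2$ and $g$ has core $\kappa$ with $|\kappa|\le\ell_{j+1}$, then $\Psi_{j+1}(g)\le\Psi_j(g)-3u(\kappa)$.

To prove (W3), we first check that
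\begin{equation}\label{drop}
\Psi_{j+1}(g)\le\Psi_j(g)-3\Phi_j(g)-144\eta\,\#\{y\in I_g:4y\ge\ell_j\}.
\end{equation}
Inside a stage this is an equality. At the end of stage $s$, the last term of $m_{j+1}$ has to replace $3\sum_i\Phi_i(g)$. This sum vanishes unless $|g|\ge\eta N_s$. In that case at least half the sites of $g$ satisfy $2y\ge\eta N_s$, so Lemma~\ref{count} and $2600\ge6\cdot432$ give \eqref{drop}.

Now if $|\kappa|\ge\eta\ell_j$, then $\Phi_j(g)\ge u(\kappa)$. Otherwise $3u(\kappa)\le36\eta\ell_j$ by \eqref{single}, while at least $\ell_j/4$ sites of $g$ satisfy $4y\ge\ell_j$. In both cases \eqref{drop} gives (W3).

\section{E--- Proof that the iteration converges}

Let $b_j=b(1+\ell_j^{-1/4})$ and $\gamma_j=(b_j-b_{j+1})/2$. Then $\gamma_j\ell_j\ge b\ell_j^{3/4}/21\ge40b\sqrt{\ell_j}$. Define
\[
w_j(g)=x_g^{\beta+b_j\max(|g|,\ell_j)}e^{\Psi_j(g)},\qquad w'_j(g)=x_g^{(b_j-\gamma_j)\max(|g|,\ell_j/2)}e^{\Psi_{j+1}(g)} .
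\]
Let $P_s$ be the complex polydisc centred at $\xi$ with radii $\rho_s(y)=\vartheta_s(y)X^{-bN_s/4}$. These polydiscs decrease with $s$. For $V_j$, $D_j$ and $B_j$ with $j$ in stage $s$, the modulus of a coefficient now means its supremum over $P_s$. The weights are computed at the centre.

\begin{lemma}\label{conv}
For $\theta\in G_s$, the steps $j<p(s+1)$ are defined, their coefficients are analytic on the corresponding polydiscs, and
\begin{equation}\label{ind}
\|B_j\|_{w'_j}\le X^{-\gamma_j\ell_j/2},\qquad\|V_{j+1}\|_{w_{j+1}}\le1 .
\end{equation}
\end{lemma}
\begin{proof}
Since $w_0\le w_*$, \eqref{start} gives $\|V_0\|_{w_0}\le1$. Let $j$ be in stage $s$, and assume $\|V_i\|_{w_i}\le1$ for $i\le j$.

\emph{The diagonal part.} Put $\tilde E_j=\sum_{i<j}D_i$. By (W3) and $b_i-b_j\ge2\gamma_i$,
\begin{equation}\label{Eb}
\sum_{f:\,y\in I_f}|\tilde E_{j,f}|\,x_f^{\beta+b_j|f|}e^{\Psi_j(f)}\le\sum_{i<j}X^{-2\gamma_i\ell_i}\le1 .
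\end{equation}
Let $i\le j$ be in stage $s'$. A unit $f$ of $D_i$ has $w_i(f)\ge x_f^{\beta+b\ell_i}$, and its sites are at most $2\ell_ix_f$. Hence
\begin{equation}\label{Db}
\sum_{f:\,y\in I_f}\frac{|D_{i,f}|}{\min_{I_f}\rho_{s'}}\le(2\ell_i)^{\beta+b\sqrt{\ell_i}}X^{-3b\ell_i/4+b\sqrt{\ell_i}}\le X^{-b\ell_i/2}.
\end{equation}

\emph{Dependence on the fields.} This paragraph uses only $\theta\in G_{s-1}$. Let $\xi'$ belong to $P_s$, or come from another point of $G_{s-1}$. Let $g$ have core $\kappa$, and let $k_y\in\{0,\pm1\}$ be the change of $S^z_y$ under $g$. We claim that
\begin{equation}\label{Lip}
\Big|\omega_{ps}(g;\xi)-\omega_{ps}(g;\xi')-\sum_yk_y(\xi_y-\xi'_y)\Big|\le\sum_{y:\,\dist(y,I_\kappa)\le N_s}X^{-\frac b4(1+\dist(y,I_\kappa))}|\xi_y-\xi'_y| .
\end{equation}
Consider $D_{i,f}$ with $i$ in stage $s'<s$. If the restriction of $\xi'$ to $I_f$ lies in $P_{s'}$, apply the Schwarz lemma. Otherwise $\max_{I_f}|\xi-\xi'|\ge\min_{I_f}\rho_{s'}$, and we bound the two values separately, using \eqref{Db} at both centres. In total, $D_i$ contributes at most $4X^{-b\ell_i/2}$ to the coefficient of $|\xi_y-\xi'_y|$. It contributes only if $\frac32\ell_i\ge1+\dist(y,I_\kappa)$. The term $Q_{\rm d}$ contributes at most $CX^{-2a}$, and only at distance at most one. Summing over $i$ proves \eqref{Lip}.

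\emph{The denominators.} Let $|\kappa|\le N_{s+1}$, and let $\bar\rho$ be the maximum of $\rho_s$ within distance $N_{s+1}$ of $I_\kappa$. Use \eqref{Lip}, and \eqref{Db} for $ps\le i<j$. For $\zeta\in P_s$ this gives
\[
|\omega_j(g;\zeta)-\omega_{ps}(g;\xi)|\le CN_{s+1}\bar\rho\le(CN_s)^{C\sqrt{N_s}}X^{-bN_s/4}\vartheta_s(x_\kappa)\le\tfrac12e^{-12N_{s+1}}\vartheta_s(x_\kappa).
\]
By \eqref{single}, every $g$ with core $\kappa$ therefore satisfies, on $P_s$,
\begin{equation}
|\omega_j(g)|\ge\omega_*:=\tfrac12\vartheta_s(x_\kappa)e^{-u(\kappa)} .
\end{equation}

\emph{The generator.} Write $\ell=\ell_j$. Fix a unit $h$ of $O_j$, with core $\kappa$ and left end $x$. For an extension $g$ of $h$, consider the units $f$ of $\tilde E_j$ inside $I_g$ that meet $I_\kappa$ and agree with one of the two configurations of $g$. Let $\Sigma_L$, $\Sigma_R$ and $\Sigma_{LR}$ be the sums of $|\tilde E_{j,f}|$ over those that contain the left end, the right end, and both ends of $g$. The units of $E_0$ have length at most two, so they do not affect differences at $m\ge2$ or at $n\ge2$. Putting the fractions over common denominators gives
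\[
|c(h,g)|\le\begin{cases}4/\omega_*,&m,n\le1,\\2\Sigma_L/\omega_*^2,&m\ge2,\ n\le1,\\2\Sigma_R/\omega_*^2,&m\le1,\ n\ge2,\\\Sigma_{LR}/\omega_*^2+2\Sigma_L\Sigma_R/\omega_*^3,&m,n\ge2 .\end{cases}
\]
In each term, $g$ is the product of at most two such units $f$ with one of the at most nine extensions $\bar h$ of $h$ having $m,n\le1$. These factors determine $g$.

Let $\Theta$ be the weight $w'_j$ with $\Psi_{j+1}$ replaced by $\Psi_j$. By (W2), $\Theta(\bar h)\le(2\ell x)^{6b}\Theta(h)$, and a factor $f$ multiplies $\Theta$ by at most $x_f^{b_j|f|}e^{\Psi_j(f)}$. By \eqref{Eb} and \eqref{elem},
\[
\Sigma:=\sum_{f\text{ meeting }I_\kappa}|\tilde E_{j,f}|\,x_f^{b_j|f|}e^{\Psi_j(f)}\le2\ell\,(\ell/x_\kappa)^\beta .
\]
The factor $x_\kappa^\beta$ cancels in $\Sigma/\omega_*$. Since $x_\kappa\le2\ell x$, we obtain
\begin{equation}\label{hom}
\sum_g|c(h,g)|\Theta(g)\le C(2\ell x)^{6b}\frac{\Theta(h)}{\omega_*}\Big(1+\frac\Sigma{\omega_*}\Big)^2\le(C\ell)^{C\sqrt\ell}x^{9b\sqrt\ell}\,e^{3u(\kappa)}x^\beta\Theta(h).
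\end{equation}

If $|h|\ge\ell/2$, then $w'_j(g)\le e^{-3u(\kappa)}\Theta(g)$ by (W3), and $x^\beta\Theta(h)\le x^{-\gamma_j\ell}w_j(h)$. If $|h|<\ell/2$, then $w'_j\le\Theta$ and $x^\beta\Theta(h)\le x^{-\gamma_j\ell-b\ell/2}w_j(h)$, while $e^{3u(\kappa)}\le e^{18\ell}\le X^{b\ell/2}$. In both cases $e^{3u(\kappa)}$ is absorbed. Finally, if $g$ contains $y$, then $h$ lies within distance $\ell$ of $y$. Hence
\[
\|B_j\|_{w'_j}\le(C\ell)^{C\sqrt\ell}X^{9b\sqrt\ell-\gamma_j\ell}\le X^{-\gamma_j\ell/2}.
\]

\emph{The new perturbation.} A product $g$ of $h_0,\dots,h_n$ with $n\ge1$ satisfies $x_g\le x_{h_i}$ and
\[
\max(|g|,\ell_{j+1})\le\max(|h_0|,\ell)+\sum_{i\ge1}\max(|h_i|,\ell/2).
\]
By (W2) and (W3), Lemma~\ref{lie} applies to the weights $w_{j+1},w_j,w'_j$ with $t=\gamma_j\ln X$. Also $\|R_j\|_{w_{j+1}}\le X^{-2\gamma_j\ell}$, because the units of $R_j$ are longer than $\ell_{j+1}$. So \eqref{step} gives
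\[
\|V_{j+1}\|_{w_{j+1}}\le X^{-2\gamma_j\ell}+\sum_{n\ge1}\Big(\frac{4X^{-\gamma_j\ell/2}}{\gamma_j\ln X}\Big)^n\le1
\]
for large $X$, uniformly in $j$. The series converge uniformly on $P_s$, which preserves analyticity.
\end{proof}

\section{F--- Probability of the non-resonant set}

\begin{lemma}\label{ball}
Let $g_1,\dots,g_m$, $m\le q$, be fixed units whose cores $\kappa_i$ form a triangular list and have length at most $2N_{s+1}$. Then
\[
\mathbb P\big(\theta\in G_{s-1},\ |\omega_{ps}(g_i)|\le t_i\text{ for all }i\big)\le\prod_it_i\,x_{\kappa_i}^{\beta-1+b\sqrt{N_s}/4}.
\]
\end{lemma}
\begin{proof}
\emph{Case (I).} Let $y_i$ be the distinct ends, and fix all fields except the $\xi_{y_i}$. After ordering, the matrix $(k_{y_{i'}}(g_i))$ is triangular, with diagonal entries $\pm1$ and other entries in $\{0,\pm1\}$. Its inverse has norm at most $2^q$ in the maximum norm. The remainder in \eqref{Lip} has Lipschitz constant at most $qX^{-b/4}\le2^{-q-1}$.

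So on the section of $G_{s-1}$ the map $(\xi_{y_i})\mapsto(\omega_{ps}(g_i))$ is injective, with a $2^{q+1}$-Lipschitz inverse. The set in question thus has Lebesgue measure at most $C\prod_it_i$. The density of $\xi_{y_i}$ is at most $Cy_i^{\beta-1}\le C(2N_{s+1}x_{\kappa_i})^{\beta-1}$. This gives the bound for large $X$.

\emph{Case (II).} Here there is one core $\kappa$. Put $x=x_\kappa$ and $n=|\kappa|$. We construct a polynomial in $1/y$ that singles out the site $x$. Let
\[
T(y)=x-\frac{x^2}y,\qquad Z=T(x+n)\in[\tfrac12,n],\qquad k=\lceil2\sqrt Z\rceil\le4\sqrt Z .
\]
The formula $\mathcal K(\sin^2\phi)=\big(\frac{\sin k\phi}{k\sin\phi}\big)^4$ defines a polynomial $\mathcal K$ of degree $2k-2$, whose coefficients have absolute sum at most $C^k$. It satisfies $\mathcal K(0)=1$ and $0\le\mathcal K(z)\le(k^2z)^{-2}$ on $(0,1]$. From $|\sin k\phi/\sin\phi|\le ke^{k|\operatorname{Im}\phi|}$ we also get $|\mathcal K(z)|\le\exp\big(4k\sqrt{\dist(z,[0,1])}\big)$ for real $z$. Define
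\[
\chi(y)=(x/y)^2\,\mathcal K\big(T(y)/Z\big)=\sum_{i=2}^{2k}v_iy^{-i}.
\]

Then $\chi(x)=1$. For $1\le d\le n$ we have $T(x+d)=xd/(x+d)$, so $|\chi(x+d)|\le1/(16d^2)$. To the right of this range, $0\le T(x+n+d)-Z\le d$. To the left, $x/(x-d)\le1+d$ and $|T(x-d)|\le d(1+d)$. Therefore
\[
\sum_{y\in I_\kappa\setminus\{x\}}|\chi(y)|\le\tfrac18,\qquad|\chi(y)|\le e^{C\dist(y,I_\kappa)} .
\]
Since $n\le3N_s$, we have $k\le7\sqrt{N_s}$ and $\|v\|_1\le x^2C^k(4x^2)^{2k-2}\le x^{35\sqrt{N_s}}$.

If $\theta$ and $\theta+tv$ both lie in $G_{s-1}$, their fields differ by $t\chi$. The site $x$ is flipped, so by \eqref{Lip} their values of $\omega_{ps}(g_1)$ differ by at least $|t|/2$. Hence the event meets each line $\theta+\mathbb Rv$ in a set of $t$ of diameter at most $4t_1$. The projection of the cube $[-\delta,\delta]^{2k-1}$ along $v$ has volume $(2\delta)^{2k-2}\|v\|_1/\|v\|_2$. By Fubini's theorem the probability is at most $2t_1\|v\|_1/\delta\le t_1x^{b\sqrt{N_s}/4}$.
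\end{proof}

Suppose that $\theta\in G_{s-1}$ and $u(\kappa)>k$ for an integer $k\ge0$. Then some $g$ with core $\kappa$ has $|\omega_{ps}(g)|<\vartheta_s(x_\kappa)e^{-k}$. Restrict $g$ to the sites within distance $n_k=\lceil5\sqrt{N_s}+k/10\rceil$ of $I_\kappa$. Every contributing diagonal unit that is lost contains an end of $\kappa$ and is longer than $n_k$. By \eqref{Eb} at $j=ps$, the lower bound on $m_{ps}$, and \eqref{elem}, the frequency changes by at most
\[
2x_\kappa^{-\beta-bn_k/5}\le2\vartheta_s(x_\kappa)e^{-k}.
\]
So one of at most $4^{n_k+1}\le16\cdot4^{5\sqrt{N_s}}e^{k/2}$ fixed units has $|\omega_{ps}|\le3\vartheta_s(x_\kappa)e^{-k}$. For a list as in \eqref{NR}, Lemma~\ref{ball} now gives
\begin{equation}\label{tail}
\mathbb P\big(\theta\in G_{s-1},\ u(\kappa_i)>k_i\text{ for all }i\big)\le\prod_ie^{-k_i/2}x_{\kappa_i}^{-1-b\sqrt{N_s}/2}.
\end{equation}

If \eqref{NR} fails, delete the members with $u=0$. The remaining list is nonempty, and there are integers $0\le k_i<u(\kappa_i)$ with $\sum_ik_i\ge12|g|+\lambda\sum_i\mis(\kappa_i,g)-q$. The sum of \eqref{tail} over such integers is at most
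\[
Cx_g^{-1-b\sqrt{N_s}/2}\exp\Big(-3|g|-\frac\lambda4\sum_i\mis(\kappa_i,g)\Big).
\]
Summing the mismatch factors over lists gives at most $q\big[|g|^2(1+3e^{-\lambda/4})^{|g|}\big]^q\le q|g|^{2q}e^{|g|}$, by the choice of $\lambda$. There are $4^{|g|}$ units on a given interval, and $4e^{-2}<1$, so the sum over $g$ with a given left end converges. For $G=\bigcap_sG_s$ we conclude that
\[
1-\mathbb P(G)\le C\sum_{s\ge0}\sum_{x>X}x^{-1-b\sqrt{N_s}/2}\le W^{-c}.
\]
The set $G$ does not depend on $L$.

\section{G--- Proof of Theorem 1}

Let $\theta\in G$. In a finite chain, \eqref{ind} shows that $V_j\to0$ and $\sum_j\|B_j\|<\infty$ in operator norm. So
\[
Y=e^{-B'}e^{-B''}e^{-B_0}e^{-B_1}\cdots
\]
converges to a unitary, and $Y^\dagger HY=E_0+\sum_jD_j$ is diagonal.

Let $\pi(g)=\prod_{y\in I_g}y^{b/8}$, and number the generators in $Y$ by $i=1,2,\dots$. By Section B, \eqref{ind} and (W1), the $i$th generator has norm at most $4^{-i-1}$ in the weight $\pi^2$. Apply Lemma~\ref{lie} to it with $t=2^{-i}$, passing from the weight $\pi e^{(1-2^{-i})|g|}$ to $\pi e^{(1-2^{1-i})|g|}$. The conjugation multiplies the norm by at most $(1-2^{-i})^{-1}$. The product of these factors converges, so $\|\tau^\mu_r-S^\mu_r\|_\pi\le Cx^{b/8}$ with $x=X+r$.

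Every unit in $\tau^\mu_r-S^\mu_r$ contains $x$ and has length at least two. Those of length at most $d+1$ lie in $[x-d,x+d]$. By \eqref{elem}, the others have total norm at most
\[
Cx^{b/8}\Big(\frac{x+d}{2e}\Big)^{-b(d+2)/8}\le\varepsilon_r(d),\qquad d\ge0,
\]
for a suitable $c>0$. This proves (a).

The relations \eqref{algebra} hold with $\Omega_r$ equal to the change of $E_0+\sum_jD_j$ when the spin at $x$ is raised. For $d\ge1$, a unit that contains $x$ and leaves $[x-d,x+d]$ has length at least $d+2\ge3$, so it belongs to some $D_j$. By \eqref{Eb}, (W1) and \eqref{elem}, these coefficients have absolute sum at most $((x+d)/2e)^{-b(d+2)/4}\le\varepsilon_r(d)$. This proves (b). \qed

\section{H--- Proof of Theorem 2}

We return to the labels $r$ and use only the decomposition \eqref{V0}, with $\Gamma_r=W$ in case (a). In both cases $\Gamma_r\le\Gamma_{r+1}\le2\Gamma_r$. In a product $g$ containing $y$, each inverse gradient is therefore at most $C\min(W^{-1},2^{|g|}\Gamma_y^{-1})$. The counting of Section B gives
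\begin{equation}\label{Vloc}
\sum_{g:\,y\in I_g}|V_{0,g}|e^{3|g|}\le C\Gamma_y^{-2},
\end{equation}
and the terms of degree at least three contribute at most $CW^{-1}\Gamma_y^{-2}$. The rotation $e^{B''}e^{B'}$ changes a bounded three-site operator by $O(1/W)$. Up to this error we may evolve with $E_0+V_0$.

In case (a), $Q_{\rm d}$ telescopes to the two end sites, so $[E_0,A_j]=\omega_jA_j$. Duhamel's formula and \eqref{Vloc} give the stated bound on $A_j(t)$.

Next let $V(t)=e^{iE_0t}V_0e^{-iE_0t}$. Since $E_0$ is diagonal and nearest-neighbour, this conjugation enlarges each support by at most one site on each side, and it does not change which sites are flipped. Two applications of Duhamel's formula, together with \eqref{Vloc}, give in operator norm
\begin{equation}\label{dyson}
S^z_r(t)-S^z_r=i\int_0^t[V(t'),S^z_r]\,dt'+O(t^2\Gamma_r^{-4}).
\end{equation}

Let $\sigma$ and $\sigma'$ equal $\uparrow\downarrow\uparrow\uparrow\downarrow\downarrow$ and $\uparrow\uparrow\downarrow\downarrow\uparrow\downarrow$ on the sites $r-1,\dots,r+4$, and let them agree elsewhere. They have the same dipole moment $\sum_yyS^z_y$ and the same $H_{\rm ZZ}$ energy. The degree-two part of $V_0$ is
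\[
\tfrac12\ad_{B'}^2H_{\rm ZZ}+\tfrac13\ad_{B'}^2H_{\rm XX}+[B'',H_{\rm ZZ}] .
\]
The last two terms change the dipole moment. In the first, the two hops act on the bonds $(r,r+1)$ and $(r+2,r+3)$. The mixed second difference of $H_{\rm ZZ}$ under these hops comes from the bond $(r+1,r+2)$ and has modulus $|\Delta|$. Thus, for large $W$,
\[
|\langle\sigma|V_0|\sigma'\rangle|=\frac{J^2|\Delta|}{4F_rF_{r+2}}+O(W^{-1}\Gamma_r^{-2})\ge\frac{J^2|\Delta|}{8\Gamma_r^2}.
\]

Put $\omega=E_0(\sigma')-E_0(\sigma)$, which does not depend on the other spins, and suppose that $|\omega|\le\Gamma_r^{-2}$. At $t=t_0\Gamma_r^2$ with $t_0\le1$, the $(\sigma,\sigma')$ element of the integral in \eqref{dyson} has modulus at least $t_0J^2|\Delta|/16$. Such $\sigma$ form a fraction $2^{-6}$ of all configurations. In the normalized Hilbert-Schmidt norm, the original dynamics therefore obeys
\[
\|S^z_r(t)-S^z_r\|_2\ge\frac{J^2|\Delta|}{128}\,t_0-Ct_0^2-\frac CW .
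\]
Fix $t_0$ small and take $W$ large. Since $\|S^z_r(t)-S^z_r\|_2^2=\frac12-2\langle S^z_r(t)S^z_r\rangle$, this gives \eqref{decay}.

In case (a), $\omega=0$, and the proof is complete. In case (b), $\omega$ depends only on $\theta_{r-1},\dots,\theta_{r+4}$, and
\[
\omega=\theta_r-\theta_{r+1}-\theta_{r+2}+\theta_{r+3}+o(1)\qquad(r\to\infty)
\]
uniformly in $\theta$. Suppose that $r$ is large and $|\theta_{r+1}|,|\theta_{r+2}|,|\theta_{r+3}|\le\delta/8$. As a function of $\theta_r$, $\omega$ then has a zero in $[-\delta/2,\delta/2]$ and slope at most two in modulus. Hence $\mathbb P(|\omega|\le\Gamma_r^{-2})\ge c\Gamma_r^{-2}$. These events are independent for $r\in6\mathbb N$, and their probabilities have a divergent sum when $a\le1/2$. The second Borel-Cantelli lemma proves (b). \qed

\end{document}
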